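# The classification of Eulerian multiple zeta values over $\mathbb F_q[\theta]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every $q$ and in every depth, which of Thakur's multiple zeta values are rational multiples of a power of the Carlitz period. This proves the conjecture of Lara Rodríguez–Thakur and Chang–Papanikolas–Yu. The starting point is Tsui's observation that every linear relation between multiple zeta values holds for the truncated sums, up to a multiple of one universal boundary term.

## 1. Introduction

Let $q$ be a power of a prime $p$. Put $K=\mathbb F_q(\theta)$ and $K_\infty=\mathbb F_q((1/\theta))$, and let $\mathbb C_\infty$ be the completed algebraic closure of $K_\infty$. An *index* is a tuple $\mathbf s=(s_1,\dots,s_r)$ of positive integers. It has depth $r$ and weight $w=s_1+\dots+s_r$. Write $\mathbf s^-=(s_2,\dots,s_r)$ and $S_{<d}(\varnothing)=1$, and put

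$$S_d(a)=\sum_{\substack{\alpha\in\mathbb F_q[\theta]\text{ monic}\\ \deg\alpha=d}}\alpha^{-a},\qquad S_d(\mathbf s)=S_d(s_1)S_{<d}(\mathbf s^-),\qquad S_{<d}(\mathbf s)=\sum_{0\le d'<d}S_{d'}(\mathbf s).$$

Thakur's multiple zeta value is $\zeta(\mathbf s)=\sum_{d\ge0}S_d(\mathbf s)\in K_\infty$.

Let $\pi$ be the Carlitz period. The index $\mathbf s$ is *Eulerian* if $\zeta(\mathbf s)\in K\pi^w$, and *zeta-like* if $\zeta(\mathbf s)\in K\zeta(w)$. By Carlitz's analogue of Euler's theorem, $(w)$ is Eulerian exactly when $q-1$ divides $w$. We settle all other depths.

**Theorem A.** *An index of depth $r\ge2$ is Eulerian if and only if it is $p^e$ times one of the following, for some $e\ge0$.*

- **(A)** $\mathbf A_{n,r}=\bigl(q^n-1,\ q^n(q-1),\ q^{n+1}(q-1),\ \dots,\ q^{n+r-2}(q-1)\bigr)$, *with $n\ge1$.*
- **(B)** $\mathbf B_n=\bigl(q^n(q-1),\ q^{n+2}-1-q^n(q-1)\bigr)$, *with $n\ge1$.*
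- **(C)** $\bigl(q-1,\ (q-1)^2\bigr)$.
- **(D)** *Only for $q=2$:* $(3,5)$; $(1,2,5)$; $(1,1,2,4,\dots,2^{r-2})$ *with $r\ge3$; and* $(1,3,4,8,\dots,2^{r-1})$ *with $r\ge2$.*

Chang [Cha, Cor. 2.3.3] proved that $\zeta(\mathbf s)$ and $\pi$ are algebraically independent unless $\mathbf s$ is Eulerian. This gives:

**Corollary.** *For every other index of depth at least two, $\zeta(\mathbf s)$ and $\pi$ are algebraically independent over $K$.*

The method also restricts zeta-like indices of arbitrary weight.

**Theorem B.** *If $\mathbf s$ is zeta-like, then $(q-1)s_i\le s_{i+1}$ for $1\le i<r$. In particular, a zeta-like pair of weight at most $q^2$ has the form $(i,j(q-1))$ with $i\le q$ and $j\ge i$.*

### Previous results

The list in Theorem A was conjectured from computer data by Lara Rodríguez and Thakur [LT, §4] and by Chang, Papanikolas and Yu [CPY, §6.2]. See also [Th17, §7.3] and [CNP]. The following was known.

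- The listed indices are Eulerian, by Lara Rodríguez–Thakur [LT] and Chen [Che].
- If $\mathbf s$ is zeta-like, then $\mathbf s^-$ is Eulerian [CPY].
- There are algorithms that decide whether one given index is Eulerian [CPY] or zeta-like [KL].

Later work found a basis of the space of multiple zeta values [CCM, IKLNP], generators of the linear relations [CCM, Hu], and a polynomial basis of the algebra [Lai]. These results do not say which individual values lie in $K\pi^w$. To my knowledge, completeness of the list had only been checked in bounded weight, even for $q=2$ in depth two.

### What is new

The new results are the "only if" part of Theorem A, and Theorem B. In the numbering of the arXiv version of [LT], Theorem A contains Conjectures 4.3(1) and 4.5. Theorem B proves the lower bound in Conjecture 4.1(1) and the open direction of Conjecture 4.4. We do not classify the zeta-like indices whose weight is not divisible by $q-1$.

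### Method

To compare $\infty$-adic and finite multiple zeta values, Tsui [Ts] truncates the relations of [CCM] at degree $d$. The sums telescope, and what remains is $\ell_{d-1}^{-q}$ times a truncated sum of weight $w-q$, where $\ell_d=\prod_{i=1}^d(\theta-\theta^{q^i})$. Tsui then reduces modulo primes of degree $d$.

We instead divide by the boundary term and repeat. This descent shows that the truncated sums of an Eulerian index are polynomials in $S_{<d}(q-1)$ and $\ell_{d-1}^{-q}$. An analytic function interpolating them must therefore have zeros of very high order at the points corresponding to small $d$. We then count its zeros near those points in terms of base-$p$ digits, and compare.

The interpolation of power sums in the variable $\theta^{q^d}$ goes back to Anderson and Thakur [AT], and the use of such a Mahler variable to Denis [De]. The polynomiality in Corollary 3.4 is closely related to the difference equations in the criterion of [CPY].

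## 2. Notation and quoted results

Put $\theta_i=\theta^{q^i}$ for $i\in\mathbb Z$, and $D_i=\prod_{0\le j<i}(\theta_i-\theta_j)$. We set $1/\ell_d=0$ for $d<0$. The symbol $\propto$ means equality up to a factor in $K^\times$ that does not depend on $d$ or on any variable. We write $[x^n]$ for the coefficient of $x^n$.

A *$p$-power* is $p^e$ with $e\ge0$. The *pieces* of $n$ are the $p$-powers in its base-$p$ expansion, each repeated as often as its digit says. Write $n'\preceq n$ if $n'$ is a sum of some of these pieces. By Lucas's theorem, $n'\preceq n$ is equivalent to $p\nmid\binom n{n'}$.

Extend $S_d$, $S_{<d}$ and $\zeta$ linearly to formal $K$-combinations of indices. On nonempty indices put $S_d=0$ for $d<0$. We use the following published results.

**(Q1)** (Carlitz; see [Th04].) For $d\ge0$,
$$E_d(x):=D_d^{-1}\prod_{\deg\alpha<d}(x-\alpha)=\sum_{i=0}^d\frac{x^{q^i}}{D_i\,\ell_{d-i}^{q^i}},\qquad E_d(\theta^d)=1.$$
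Logarithmic differentiation of $E_d-1$ and $E_d$ gives
$$S_d(a)=[x^{a-1}]\frac{\ell_d^{-1}}{1-E_d(x)},\qquad S_{<d}(b)=[x^{b-1}]\frac{\ell_d^{-1}}{E_d(x)}\quad\text{if }(q-1)\mid b.$$

**(Q2)** (See [LT, §5].) We have $S_d(a)=\ell_d^{-a}$ for $1\le a\le q$, and
$$S_d(q^n-1)=\frac{\ell_{d+n-1}}{\ell_{n-1}\ell_d^{q^n}},\qquad S_{<d}(q^n-1)=\frac{\ell_{d+n-1}}{\ell_n\ell_{d-1}^{q^n}}.$$
If $1\le m\le q$ and $0\le k_i<k$, then $S_{<d}\bigl(\sum_{i=1}^m(q^k-q^{k_i})\bigr)=\prod_{i=1}^mS_{<d}(q^k-q^{k_i})$.

**(Q3)** Every $\zeta(\mathbf s)$ is nonzero [Th09]. If $\mathbf s$ is zeta-like of depth at least two, then $\mathbf s^-$ is Eulerian [CPY].

Since $|\pi|=|\theta|^{q/(q-1)}$, an Eulerian index has weight divisible by $q-1$. So it is zeta-like, all its tails are Eulerian, and all its entries are divisible by $q-1$.

**(Q4)** ([Th10]; [CCM, Prop. 2.7].) There is a bilinear product $*$ on formal combinations that adds weights and satisfies $S_{<d}(\Phi*\Psi)=S_{<d}(\Phi)S_{<d}(\Psi)$ for all $d\ge0$.

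**(Q5)** ([CCM, §3, Thm. 5.3, Prop. A.4]; see also [Ts, §§2.3–2.4].) In weight $w\ge1$, the kernel of $\zeta$ is spanned by elements $\Phi+\Psi$ of the following kind. Both $\Phi$ and $\Psi$ have weight $w$, and
$$S_d(\Phi)+S_{d+1}(\Psi)=0\quad\text{for all }d\in\mathbb Z.$$
Moreover $\Psi$ is the concatenation $(1,(q-1)*\Theta)$ for a combination $\Theta$ of weight $w-q$, possibly zero.

## 3. Interpolation and descent

### 3.1 Analytic conventions

Let $\mathcal O$ be the ring of power series in $v$ over $\mathbb C_\infty$ that converge on $|v|<1$. Put $u=-v^{q-1}$ and $(\sigma f)(v)=f(v^q)$, so that $\sigma u=u^q$. Fix $\iota$ with $\iota^{q-1}=-\theta$. For $d\in\mathbb Z$ put
$$v_d=\iota^{-q^{d+1}},\qquad u_d=u(v_d)=1/\theta_{d+1}.$$
An element of $\mathcal O$ is determined by its values at $v_d$ for large $d$, since $v_d\to0$.

For $f=\sum f_nv^n\ne0$, put $\|f\|_d=\max_n|f_nv_d^n|$. This norm is multiplicative. We use the following terms.

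- The monomials attaining the maximum are *dominant at level $d$*.
- $f\approx_d g$ means $\|f-g\|_d<\|g\|_d$.
- If $\|f\|_d\le1$, its *reduction at level $d$* is the polynomial in $\tau=v/v_d$ obtained by reducing the coefficients of $f(v_d\tau)$.
- $\operatorname{ord}_df$ is the order of vanishing at $v_d$.
- $N_d(f)$ is the number of zeros in the disc $|v-v_d|<|v_d|$, with multiplicity.

Thus $\operatorname{ord}_df\le N_d(f)$. By Weierstrass preparation, if $\|f\|_d=1$, then $N_d(f)$ is the order of the reduction at $\tau=1$. Hence $f\approx_dg$ implies $N_d(f)=N_d(g)$.

For a series in $u$, these orders and zero counts can be computed in the variable $y=u/u_d=\tau^{q-1}$, because $p\nmid q-1$. The number of zeros of such a series in the $u$-disc $|u|\le|u_d|$ is the largest $u$-degree of a dominant monomial.

Finally, $\|\sigma f\|_d=\|f\|_{d+1}$ and $\operatorname{ord}_d\sigma f=q\operatorname{ord}_{d+1}f$. If $f(0)=0$, then $\|f\|_{d+1}<\|f\|_d$.

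### 3.2 The interpolating functions

For $i\ge0$ define
$$\Pi_i(u)=\prod_{j\ge0}(1-\theta_iu^{q^j}),\qquad \Pi=\Pi_0,\qquad e_i=\frac{\pi^{q^i}}{D_i}\,v\,\Pi_i(u),\qquad E(x)=\sum_{i\ge0}e_ix^{q^i}.$$
Here we use the usual product formula $\pi=1/(v_0\Pi(u_0))$. Since $\Pi_i=\Pi^{q^i}\prod_{j<i}(1-\theta_iu^{q^j})$, the quotients $\varphi_i=e_i/e_0$ lie in $\mathcal O$ and are series in $u$. The definitions give
$$\sigma e_0=\frac{e_0}{\theta-1/u},\qquad \sigma e_{i+1}=\frac{e_i^q}{\theta_{i+1}-\theta}.\tag{1}$$
Also $e_0(v_0)=1$, and $e_i(v_0)=0$ for $i\ge1$. By induction, $e_i(v_d)=1/(D_i\ell_{d-i}^{q^i})$ for $d\ge0$. So $E$ specializes to $E_d$ at $v_d$.

Put $F_a=[x^{a-1}]\,e_0/(1-E(x))$. This is a polynomial over $\mathbb F_p$ in the $e_i$. It is homogeneous of weight $a$ when $e_i$ has weight $q^i$. Hence
$$F_a\in\mathcal O\cap\pi^avK[[v]],\qquad F_a(v_d)=S_d(a)\quad(d\ge0).$$
Define $Z_\varnothing=1$ and
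$$Z_{\mathbf s}=\zeta(\mathbf s)-\sum_{j\ge0}\sigma^j(F_{s_1}Z_{\mathbf s^-})\in\mathcal O.\tag{2}$$
Then $Z_{\mathbf s}(0)=\zeta(\mathbf s)$, and by induction $Z_{\mathbf s}(v_d)=S_{<d}(\mathbf s)$ for $d\ge0$. Moreover
$$\sigma Z_{\mathbf s}=Z_{\mathbf s}+F_{s_1}Z_{\mathbf s^-},\tag{3}$$
$$Z_{\mathbf s}-\zeta(\mathbf s)\approx_d-F_{s_1}Z_{\mathbf s^-}\qquad(d\in\mathbb Z).\tag{4}$$
If $q-1$ divides every entry of $\mathbf s$, these are series in $u$. Comparing values at the $v_d$ gives
$$Z_b=[x^{b-1}]\Bigl(\sum_{i\ge0}\varphi_ix^{q^i}\Bigr)^{-1}\qquad\text{if }(q-1)\mid b.\tag{5}$$
In particular, $z:=Z_{q-1}$ equals $-\varphi_1$. We record
$$z\propto\pi^{q-1}(1-\theta_1u)\,\Pi^{q-1},\qquad e_1\propto\pi^qv\,(1-\theta_1u)\,\Pi^q.\tag{6}$$

### 3.3 Descent along the boundary term

Let $\mathcal Z_w$ be the $K$-span of the $Z_{\mathbf s}$ of weight $w$, with $\mathcal Z_w=0$ for $w<0$. By (Q4), $\mathcal Z_w\mathcal Z_{w'}\subseteq\mathcal Z_{w+w'}$. The next lemma is Tsui's telescoping argument [Ts, §3.2].

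**Lemma 3.1.** *If $f\in\mathcal Z_w$ and $f(0)=0$, then $f\in e_1\mathcal Z_{w-q}$.*

*Proof.* It suffices to treat a generator $\Phi+\Psi$ from (Q5). Summing its defining relation over all degrees less than $d$ gives $S_{<d}(\Phi)+S_{<d+1}(\Psi)=0$. By (Q4) and (Q2),
$$S_{<d}(\Phi+\Psi)=-S_d(\Psi)=-S_d(1)S_{<d}(q-1)S_{<d}(\Theta)=-\frac{S_{<d}(\Theta)}{\ell_1\ell_{d-1}^q}=e_1(v_d)S_{<d}(\Theta).$$
This holds for all $d\ge0$, so it holds for the interpolating functions. ∎

**Proposition 3.2.** *Every $f\in\mathcal Z_w\cap\pi^wK[[v]]$ is a $K$-linear combination of the monomials $z^ie_1^j$ with $i,j\ge0$ and $(q-1)i+qj=w$. In particular, $\operatorname{ord}_0f\ge w/q$.*

*Proof.* We use induction on $w$; the case $w\le0$ is trivial. We have $f(0)\in K_\infty\cap K\pi^w$. If $(q-1)\nmid w$, this forces $f(0)=0$. Otherwise we arrange $f(0)=0$ by subtracting a $K$-multiple of $z^{w/(q-1)}\in\mathcal Z_w$.

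By Lemma 3.1, $f=e_1f_1$ with $f_1\in\mathcal Z_{w-q}$. By (6), $f_1\in\pi^{w-q}K[[v]]$, so the induction hypothesis applies. Finally, $\operatorname{ord}_0(z^ie_1^j)=i+j\ge w/q$. ∎

**Lemma 3.3.** *If $\mathbf s$ is Eulerian, then $Z_{\mathbf s}\in\pi^wK[[v]]$. If $\mathbf s$ is zeta-like and $\kappa=\zeta(\mathbf s)/\zeta(w)$, then $Z_{\mathbf s}-\kappa Z_w\in\pi^wK[[v]]$.*

*Proof.* The first claim follows from (2) and (Q3) by induction on the depth. For the second, the constant terms in (2) cancel, and the first claim applies to $\mathbf s^-$. ∎

**Corollary 3.4.** *If $\mathbf s$ is Eulerian, then $\operatorname{ord}_0Z_{\mathbf s}\ge w/q$, and $Z_{\mathbf s}/\Pi^w$ is a polynomial in $u$ of degree at most $w/(q-1)$.*

*Proof.* Apply Proposition 3.2. Since $(q-1)\mid w$, each exponent $j$ is divisible by $q-1$. By (6), $z^ie_1^j/\Pi^w$ is a constant times $u^{j/(q-1)}(1-\theta_1u)^{i+j}$, which has degree $w/(q-1)$. ∎

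## 4. Counting zeros near $v_0$ and $v_1$

For a positive multiple $b=(q-1)\beta$ of $q-1$, define
$$R_b(y)=\sum_{b/q<n\le\beta}\binom\beta n(1-y)^ny^{\beta-n}\in\mathbb F_p[y],\qquad \nu(b)=\min\{n>b/q:\ n\preceq\beta\}.$$
Then $R_b(0)=1$, the order of $R_b$ at $y=1$ is $\nu(b)$, and $\nu(b)\le b/(q-1)$.

**Lemma 4.1.** *We have $\|e_i\|_0=1$ for all $i$. For all $a\ge1$ we have $\|F_a\|_0=1$ and $N_0(F_a)=0$. If $(q-1)\mid b$, then $Z_b$ has reduction $R_b(y)$ at level $0$, and $\|Z_b-1\|_1<1$.*

*Proof.* Since $\pi v_0$ reduces to $1$, we have $e_0\approx_0\tau$. For $i\ge1$,
$$\pi^{q^i}v\approx_0(-\theta_1)\cdots(-\theta_i)\,\tau,\qquad D_i\approx_0\theta_i^{\,i},\qquad \Pi_i\approx_0(1-y)^{q^{i-1}}\prod_{j=0}^{i-2}\Bigl(-\frac{\theta_i}{\theta_{j+1}}y^{q^j}\Bigr).$$
So $e_i\approx_0\tau^{q^i}\eta^{q^{i-1}}$, where $\eta=1-1/y$. Thus $\|e_i\|_0=1$ and $\|F_a\|_0\le1$. As $F_a(v_0)=S_0(a)=1$, the claims about $F_a$ follow.

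Put $\psi(T)=\sum_{i\ge0}T^{q^i}$ and $X=\tau x$. Then $E(x)$ reduces to $X+\psi(\eta X^q)$. By (5), $Z_b$ reduces to
$$y^\beta\sum_{k\ge1}(-1)^k[X^{b+k}]\,\psi(\eta X^q)^k=y^\beta\sum_{n>b/q}(-\eta)^n\,[T^n]\,\psi(T)^{qn-b}.$$
We have $T=\psi-\psi^q$ and $dT=d\psi$. A change of variable in the residue gives
$$[T^n]\,\psi^{qn-b}=[\psi^{(q-1)(\beta-n)}]\,(1-\psi^{q-1})^{-n-1}=\binom\beta n.$$
Since $-\eta=(1-y)/y$, the reduction is $R_b(y)$.

The last claim follows from (4), because $\|F_b\|_1<\|F_b\|_0=1$ and $|\zeta(b)-1|<1$. ∎

**Lemma 4.2.** *If $(q-1)\mid b$ and $d\ge0$, then $\operatorname{ord}_d\bigl(Z_b-Z_b(v_d)\bigr)>b/q^{d+1}$.*

*Proof.* By (1) and Lemma 4.1, $\|e_i\|_d=|\theta|^{-dq^i}$ for $i\ge d$. Let $\alpha\in\mathbb F_q[\theta]$ have degree less than $d$. Then $E(\alpha)=\sum e_i\alpha^{q^i}$ converges uniformly on $|v|\le|v_d|$. It vanishes at $v_{d'}$ for every $d'\ge d$. Therefore
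$$E(\alpha)=0\quad\text{on }|v|\le|v_d|.\tag{7}$$

Write, as formal series in $x$,
$$E(x)/e_0=H(\ell_dE_d(x)),\qquad H(X)=\sum_{i\ge0}h_iX^{q^i},\qquad h_i\in\mathcal O,\quad h_0=1.$$
We claim that $\operatorname{ord}_dh_i\ge q^{i-1}$ for $i\ge1$.

Work in $\mathbb C_\infty[[v-v_d]]$ modulo $(v-v_d)^{q^{i-1}}$. For $j>d$, the product $\Pi_j$ has the factor $(1-\theta_{d+1}u)^{q^{j-d-1}}$. So $E/e_0$ becomes an $\mathbb F_q$-linear polynomial of degree at most $q^{d+i-1}$. Divide it on the right, under composition, by $\ell_dE_d$. The remainder has degree less than $q^d$. By (7) it vanishes at $q^d$ distinct constants, so it is zero. Hence $H$ has degree at most $q^{i-1}$ over this quotient ring, which proves the claim.

Now write $1/H(X)=1/X+\sum_{c\ge1}Y_cX^{c-1}$. Each $Y_c$ is a polynomial in the $h_i$ with $i\ge1$, homogeneous of weight $c$ when $h_i$ has weight $q^i-1$. So $\operatorname{ord}_dY_c>c/q$. By (5),
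$$Z_b-S_{<d}(b)=\sum_{c\ge1}Y_c\,[x^{b-1}](\ell_dE_d(x))^{c-1}.\tag{8}$$
A nonzero term requires $q^d(c-1)\ge b-1$, and hence $c\ge b/q^d$. ∎

For a positive multiple $a$ of $q-1$, define
$$c(a)=\min\{c\ge1:\ [x^{a-1}](x-x^q)^{c-1}\ne0\text{ in }\mathbb F_p\}.$$
Then $c(a)\le a$, and $q-1$ divides $c(a)$.

**Lemma 4.3.** *If $(q-1)\mid a$, then $Z_a-1\approx_1C\,R_{c(a)}(u/u_1)$ for some constant $C\ne0$.*

*Proof.* Take $d=1$ in the preceding proof. Then $\ell_1E_1=x-x^q$, so $h_i=\varphi_0+\dots+\varphi_i$. Let $\bar\varphi_i\in\mathbb F_p[y]$ be the reduction of $\varphi_i$ at level $0$. By (1),
$$\sigma(e_{i+1}/e_1)=\varphi_i^q\,\frac{\theta_1-\theta}{\theta_{i+1}-\theta},\qquad\text{so}\qquad e_{i+1}/e_1\approx_1\theta_1^{1-q^i}\bar\varphi_i(u/u_1).$$
Also $\varphi_1=-Z_{q-1}\approx_1-1$. Thus $\|\varphi_{i+1}\|_1=|\theta_1|^{1-q^i}$, which decreases strictly to $0$. By (7) with $\alpha=1$,
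$$h_i=-\sum_{j>i}\varphi_j\approx_1-\varphi_{i+1}\approx_1\theta_1^{1-q^i}\bar\varphi_i(u/u_1).$$

Only multiples $c$ of $q-1$ contribute to (8). For these, $Y_c$ is the same polynomial in the $h_i$ as $Z_c$ is in the $\varphi_i$. Homogeneity and Lemma 4.1 give $Y_c\approx_1\theta_1^{-c}R_c(u/u_1)$. Hence, in (8) for $Z_a$, the term $c=c(a)$ has strictly larger norm than all the others. ∎

**Proposition 4.4.** *If $\mathbf s$ is zeta-like of depth $r\ge2$, then*
$$w\le q\,\nu(s_r).\tag{I}$$
*If $(a,b)$ is Eulerian, then*
$$b/q^2<\operatorname{ord}_1Z_{a,b}\le\nu(c(a)).\tag{II}$$

*Proof.* Every multiple zeta value of depth at least two has absolute value less than $1$. By (4), Lemma 4.1 and induction,
$$Z_{\mathbf s}\approx_0\pm F_{s_1}\cdots F_{s_{r-1}}Z_{s_r}.$$
So $\|Z_{\mathbf s}\|_0=1$ and $N_0(Z_{\mathbf s})=\nu(s_r)$. The ratio $\kappa=\zeta(\mathbf s)/\zeta(w)$ satisfies $|\kappa|<1$, and $\|Z_w\|_0\le1$. Therefore $N_0(Z_{\mathbf s}-\kappa Z_w)=\nu(s_r)$. By Lemma 3.3 and Proposition 3.2, this number is at least $w/q$. This proves (I).

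By (3), Corollary 3.4 and Lemma 4.2,
$$q\operatorname{ord}_1Z_{a,b}\ge\min(\operatorname{ord}_0Z_{a,b},\ \operatorname{ord}_0Z_b)>b/q.$$
For the upper bound, (2) shows that $Z_{a,b}-(Z_a-1)$ is a constant minus $\sum_j\sigma^j(F_a(Z_b-1))$. It vanishes at $v_1$. Its norm at level $1$ is therefore at most
$$\|F_a(Z_b-1)\|_1<\|F_a\|_1=\|Z_a-\zeta(a)\|_1\le\|Z_a-1\|_1.$$
So $Z_{a,b}\approx_1Z_a-1$, and Lemma 4.3 gives $N_1(Z_{a,b})=\nu(c(a))$. ∎

## 5. Two digit lemmas

In this section, $a$ and $b$ are positive multiples of $q-1$.

**Lemma 5.1.** *If $Q=p^e$ with $e\in\mathbb Z$, and $b<qQ$, then $\nu(b)\le Q$.*

*Proof.* Let $\beta=b/(q-1)$. The claim is clear if $\beta\le Q$. Otherwise $Q<\beta<2Q$. Then $Q$ is an integer, $Q\preceq\beta$, and $Q>b/q$. ∎

**Lemma 5.2.** *Let $Q$ be a $p$-power with $a<qQ$. If $a=qQ-Q/q^j$ for some $j\ge0$, then $c(a)\le(q-1)Q$. Otherwise $c(a)<qQ/p$.*

*Proof.* Compute $S_1(a)$ in two ways: by (Q1), and by expanding $\sum_{\xi\in\mathbb F_q}(\theta+\xi)^{-a}$. This gives
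$$\sum_{c\ge1}\ell_1^{-c}\,[x^{a-1}](x-x^q)^{c-1}=-\sum_{m>0,\ (q-1)\mid m}\binom{-a}m\theta^{-a-m}.$$
Compare absolute values. We get $q\,c(a)\le a+m$ for every positive multiple $m$ of $q-1$ that adds to $a-1$ without carries in base $p$.

Put $k=qQ-a$. Since $a-1=(qQ-1)-k$, there are no carries when $m=k'+nqQ$ with $k'\preceq k$ and $n\ge0$.

Give each piece $\rho$ of $k$ the *class* $[\rho]\in\{1,p,\dots,q/p\}$ defined by $\rho/Q\in[\rho]\,q^{\mathbb Z}$. Modulo $q-1$ we have $\rho\equiv[\rho]Q$ and $k\equiv Q$. So the sum of the classes is either $1$ or at least $q$.

The sum is $1$ exactly when $k=Q/q^j$ with $j\ge0$. In that case take $m=k+(q-2)qQ$, so that $a+m=(q-1)qQ$.

Otherwise, add the classes in nonincreasing order. Each class divides $q$ and divides the preceding partial sum, so some partial sum equals $q$. Stop one step earlier. This gives $k'\preceq k$ with $0<k'<k$, whose classes add up to $q-p^e$ for some $p^e\le q/p$. Then $m=k'+(p^e-1)qQ$ is a positive multiple of $q-1$, and $a+m<p^eqQ\le q^2Q/p$. ∎

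## 6. The listed indices

That the listed indices are Eulerian is due to [LT] and [Che]. We give a short proof because we need formula (10). Put $\mathbf A_{n,1}=(q^n-1)$.

**Lemma 6.1.** *Let $\mathbf t$ be $\mathbf A_{n,r}$ or $\mathbf B_n$. Let $r$ be its depth, and write its weight as $q^m-1$. Then*
$$S_d(\mathbf t)\propto\frac{\ell_{d+m-r}}{\ell_{d+1-r}^{q^m}},\qquad S_{<d}(\mathbf t)\propto\frac{\ell_{d+m-r}}{\ell_{d-r}^{q^m}}\qquad(d\ge0),\tag{9}$$
$$Z_{\mathbf t}\propto\pi^{q^m-1}\,\Pi_r(u)^{q^{m-r}}\big/\,\Pi(u^{q^{m-r}}).\tag{10}$$
*In particular, $\mathbf t$ is Eulerian. The zeros of $Z_{\mathbf t}$ in $|u|\le|u_0|$ are the points $u_d$ with $0\le d<r$, and $\operatorname{ord}_dZ_{\mathbf t}=q^{m-d-1}$ at these points.*

*Proof.* The first formula in (9) implies the second, because
$$\frac{\ell_{d+1+m-r}}{\ell_{d+1-r}^{q^m}}-\frac{\ell_{d+m-r}}{\ell_{d-r}^{q^m}}=(\theta-\theta_m)\frac{\ell_{d+m-r}}{\ell_{d+1-r}^{q^m}}.$$
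For $r=1$, the first formula is in (Q2). For $\mathbf A_{n,r}=(q^n-1,\ q^n\mathbf A_{1,r-1})$, induction gives
$$S_d(\mathbf A_{n,r})\propto\frac{\ell_{d+n-1}}{\ell_d^{q^n}}\Bigl(\frac{\ell_d}{\ell_{d+1-r}^{q^{r-1}}}\Bigr)^{q^n},$$
as required. The second entry of $\mathbf B_n$ is $(q-1)(q^{n+1}-q^n)+(q^{n+1}-1)$. So (Q2) gives
$$S_d(\mathbf B_n)\propto\ell_d^{-q^n(q-1)}\Bigl(\frac{\ell_d}{\ell_{d-1}^q}\Bigr)^{q^n(q-1)}\frac{\ell_{d+n}}{\ell_{d-1}^{q^{n+1}}}=\frac{\ell_{d+n}}{\ell_{d-1}^{q^{n+2}}}.$$
This proves (9). Comparing values at the $v_d$ gives $Z_{\mathbf t}\propto e_r^{q^{m-r}}/\sigma^{m-r}e_0$, which is (10). The remaining claims can be read off from (10). ∎

For type (C), (Q2) gives $S_d(q-1,(q-1)^2)\propto\ell_{d-1}^{-q(q-1)}$. The sum over $d$ lies in $K\zeta(q-1)^q$.

For type (D), let $q=2$. Apart from $(3,5)$, these indices are $(1,\mathbf t)$, where $\mathbf t$ is as in Lemma 6.1 and has depth $m$ or $m-1$. By (9), we have respectively
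$$S_d(1,\mathbf t)\propto\ell_{d-m}^{-2^m}\qquad\text{or}\qquad S_d(1,\mathbf t)\propto\bigl(\theta-\theta_{d+1-m}^{2^m}\bigr)\ell_{d+1-m}^{-2^m}.$$
Now $\sum_i1/\ell_i=\zeta(1)$, and $\sum_i\theta_i/\ell_i=\sum_i(\theta/\ell_i-1/\ell_{i-1})=(\theta-1)\zeta(1)$. So $\zeta(1,\mathbf t)\in K\zeta(1)^{2^m}=K\pi^{2^m}$. Finally,
$$S_d(3,5)=\frac{S_d(3)}{S_d(2)}\,S_d(2,5)\propto\frac{\ell_{d+1}^2}{\ell_d^2\,\ell_{d-1}^8}\propto S_d(1,3)^2.$$
Since $\zeta(p\mathbf s)=\zeta(\mathbf s)^p$, this proves the "if" part of Theorem A.

## 7. Depth two

Let $(a,b)$ be Eulerian. Put $w=a+b$ and $Z=Z_{a,b}$.

### 7.1 The rough shape

By (I), $w\le qb/(q-1)$. Equivalently,
$$b\ge(q-1)a,\qquad w\ge qa.\tag{11}$$
Suppose $\nu(c(a))\le Q_0$, where $Q_0=p^e$ with $e\in\mathbb Z$. Then (II) gives $b<q^2Q_0$, and Lemma 5.1 gives $\nu(b)\le qQ_0$. By (I), we obtain the implication
$$\nu(c(a))\le Q_0\ \Longrightarrow\ w\le q^2Q_0.\tag{12}$$

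Let $Q$ be the $p$-power with $qQ/p\le a<qQ$. Suppose that $a$ is not of the form $qQ-Q/q^j$. Lemmas 5.2 and 5.1 then give $\nu(c(a))\le Q/p$. By (11) and (12), $a=qQ/p$. Since $(q-1)\mid a$, this forces $q=2$ and $a=Q=2Q-Q$, a contradiction. Hence
$$a=qQ-k,\qquad k=Q/q^j,\qquad j\ge0.$$
By Lemma 5.2, $\nu(c(a))\le Q$. So $w\le q^2Q$ by (12).

Put $\beta=b/(q-1)$, so that $\beta\ge a\ge(q-1)Q$. If $\beta<qQ$, then $(q-1)Q\preceq\beta$ and $(q-1)Q>b/q$. Thus $\nu(b)\le(q-1)Q$, and
$$qa\le w\le q(q-1)Q\le qa.$$
In this case $(a,b)=Q\cdot(q-1,(q-1)^2)$, which is of type (C).

From now on assume $\beta\ge qQ$. Then
$$w=q^2Q-\delta,\qquad b=(q-1)qQ+k-\delta,\qquad 0\le\delta\le k.\tag{13}$$
Two cases of (13) are on the list:

- If $\delta=k$, then $(a,b)=k\,\mathbf A_{j+1,2}$.
- If $k=Q$ and $\delta=Q/q^n$ with $n\ge1$, then $(a,b)=\delta\,\mathbf B_n$.

Since $a=k(q^{j+1}-1)$, (Q2) gives $F_a\propto(e_0^{q^{j+1}}/\sigma^je_0)^k$. So, up to a nonzero constant, $F_a$ equals
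$$\frac{u^Q\,\Pi(u)^{qQ}}{\Pi(u^{q^j})^k}=u^Q\,\Pi^a\prod_{0\le i<j}(1-\theta u^{q^i})^k.\tag{14}$$
This is a series in $u^Q$ without constant term. By (2), $Z\equiv\zeta(a,b)\pmod{u^Q}$.

### 7.2 The case $q\ge3$

Here $\delta>0$, because $(q-1)\mid w$. Put
$$\mu_0=\Bigl\lfloor\frac\delta q\Bigr\rfloor,\qquad \mu_1=\Bigl\lfloor\frac{a+\delta}{q^2}\Bigr\rfloor,\qquad \mu=\mu_0+\mu_1,\qquad J=\frac{Q-\delta}{q-1}.$$
Corollary 3.4 and (II) give $\operatorname{ord}_0Z\ge qQ-\mu_0$ and $\operatorname{ord}_1Z\ge Q-\mu_1$. Also $w/(q-1)=(q+1)Q+J$. By Corollary 3.4 we can write
$$Z=\zeta(a,b)\,\Pi^w(1-\theta_1u)^{qQ-\mu_0}(1-\theta_2u)^{Q-\mu_1}M(u),$$
where $M$ is a polynomial of degree at most $J+\mu$. Reducing modulo $u^Q$ gives
$$M\equiv G\pmod{u^Q},\qquad G:=\Pi^\delta(1-\theta_1u)^{\mu_0}(1-\theta_2u)^{\mu_1}.\tag{15}$$
For $i\ge0$, level $-1-i$ corresponds to $|u|=|\theta|^{-1/q^i}$. There
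$$G\approx_{-1-i}\text{const}\cdot u^{\mu+\delta(q^i-1)/(q-1)}\,(1-\theta u^{q^i})^\delta.\tag{16}$$

**Suppose $j\ge1$.** Since $a+\delta\le qQ$, we have $J+\mu\le Q/(q-1)+Q/q<Q$. So $M$ is the truncation of $G$ after degree $J+\mu$.

Since $\delta\le k\le Q/q$, we have $\delta\le J$. By (16) with $i=0$, the truncation keeps every monomial that is dominant at level $-1$. Therefore $N_{-1}(M)=\delta$ and $N_{-1}(Z)=w+\delta$.

On the other hand, $\|F_aZ_b\|_{-1}\ge1>|\zeta(a,b)|$. So $Z\approx_{-1}-F_aZ_b$ by (4). By (14) and Corollary 3.4, $N_{-1}(F_aZ_b)\ge(a+k)+b$. Hence $\delta=k$, and $(a,b)$ is of type (A).

**Suppose $j=0$**, so that $k=Q$ and $a=(q-1)Q$. Let $i\ge0$ be maximal with $q^i\delta\le Q$, and put $\xi=q^i\delta/Q\in(1/q,1]$. If $\xi=1$, then $(a,b)$ is of type (A) or (B). We assume $\xi<1$ and derive a contradiction.

For $\delta'\preceq\delta$, put $\xi'=q^i\delta'/Q$. By (16), $G$ has a nonzero coefficient in degree
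$$n=\mu+\frac{\xi Q-\delta}{q-1}+\xi'Q.$$
By (15), it is impossible that $J+\mu<n<Q$. Put
$$\lambda=\frac{1-\xi}{q-1}\in(0,1/q),\qquad \omega=1-\frac1{q-1}-\frac{q-1}{q^2}.$$
The inequality $n>J+\mu$ is equivalent to $\xi'>\lambda$. Moreover
$$\mu\le\frac\delta q+\frac{(q-1)Q+\delta}{q^2}<\frac\delta{q-1}+\frac{(q-1)Q}{q^2},$$
so $n<Q$ whenever $\xi'\le\lambda+\omega$. It therefore suffices to find $\delta'$ with $\lambda<\xi'\le\lambda+\omega$.

We have $\omega=5/18$ for $q=3$, $\omega=23/48$ for $q=4$, and $\omega>1/2$ for $q\ge5$. Call the pieces of $\delta$, multiplied by $q^i/Q$, the pieces of $\xi$. Each is at most $1/p$.

- Suppose the pieces of size at most $1/p^2$ add up to more than $\lambda$. Add them one at a time until the sum $\xi'$ first exceeds $\lambda$. Then $\xi'\le\lambda+1/4<\lambda+\omega$.
- Otherwise, since $\xi>\lambda$, some piece equals $1/p$, and $\xi\le1-1/p+\lambda$. The last inequality says $\lambda\ge1/(pq)$. Take $\xi'=1/p>\lambda$. Then $\xi'-\lambda\le(q-1)/(pq)$. This bound is $2/9$ for $q=3$, is $3/8$ for $q=4$, and is always less than $1/2$. So it is less than $\omega$.

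Both cases give the contradiction. This completes depth two for $q\ge3$.

### 7.3 The case $q=2$

Here $a=2Q-k\ge Q$ and $b=2Q+b'$, where $b'=k-\delta$. If $b'=0$, we are in type (A). Assume $0<b'\le k\le Q$.

**Step 1: $Z_b$ is a series in $u^Q$.** We count the zeros of a derivative, as in the proof of the Mason–Stothers theorem. Let $L$ be the largest power of $2$ such that $Z_b$ is a series $f(U)$ in $U=u^L$. It exists because $Z_b$ is not constant, and $f'\ne0$. Suppose that $2L\le Q$.

We have $\Pi(u)=\Pi(U^2)\prod_{1\le2^i\le L}(1-\theta u^{2^i})$, and the finite product has degree $2L-1$ in $u$. By Corollary 3.4,
$$f=V(U)\,\Pi(U^2)^b,\qquad f'=V'(U)\,\Pi(U^2)^b,$$
where $V$ is a polynomial of degree at most $2b$. As the characteristic is $2$, $V'$ is a nonzero square of degree at most $2b-2$.

For $i\ge0$, the function $f-f(1/\theta_i)$ vanishes at $U=1/\theta_i$ to order at least $b/2^i$. If $2^i>L$, this is Lemma 4.2 with $2^{d+1}=2^i/L$. If $2^i\le L$, it follows from the factor $(1-\theta u^{L/2^i})^b$ of $\Pi^b$.

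The factor $\Pi(U^2)$ does not vanish at these points. So $V'$ vanishes at $1/\theta_i$ to order at least $n_i:=\lfloor(b-1)/2^i\rfloor$. Being a square, it vanishes to order at least
$$2\lceil n_i/2\rceil=2(n_i-n_{i+1}).$$
These lower bounds add up to $2n_0=2b-2$. Hence they are all equalities.

Take $2^i=2L$, which corresponds to $u=u_0$. There $f'$ has order exactly $2\lceil n/2\rceil$, where $n=\lfloor(b-1)/(2L)\rfloor$.

By (14), $F_a$ is a series in $U^2$. By (2), $Z$ is a series in $U$, so $\sigma Z$ is a series in $U^2$. Differentiating (3) gives $dZ/dU=F_af'$. Now $F_a(v_0)=1$, and $Z$ vanishes at $u=u_0$ to order at least $w/(2L)$ in $U$. Therefore
$$2\lceil n/2\rceil\ge\Bigl\lfloor\frac{a+b-1}{2L}\Bigr\rfloor.$$
If $4L\le Q$, the right side is at least $n+2$, since $a\ge Q$. If $2L=Q$, then $n=2$ and the right side is at least $3$. Both are impossible, which proves Step 1.

**Step 2: conclusion.** By Step 1, every zero of $Z_b$ has multiplicity divisible by $Q$. Since $\operatorname{ord}_0Z_b\ge b/2>Q$, Corollary 3.4 gives
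$$Z_b=\Pi^b(1-\theta_1u)^{2Q}M(u)$$
with a nonzero polynomial $M$ of degree at most $b'$.

Put $\rho=Q-b'$, so that $0\le\rho<Q$ and $b=3Q-\rho$. At $u=\theta^{-1/2^i}$, the function $\Pi^b$ has order $2^ib$. So the order of $M$ there is congruent to $2^i\rho$ modulo $Q$. Taking least nonnegative residues,
$$\sum_{i\ge0}(2^i\rho\bmod Q)\le b'=Q-\rho.$$
Each piece $2^e$ of $\rho$ contributes $Q-2^e$ to the left side. Hence $\rho$ has at most one piece. There are three cases.

- If $\rho=0$, then $b'=k=Q$, and $(a,b)=Q\cdot(1,3)$.
- If $\rho$ is a power of $2$ and $k=Q$, then $\delta=\rho$, and $(a,b)$ is of type (B).
- If $\rho$ is a power of $2$ and $k<Q$, then $Q/2\le b'\le k\le Q/2$. So $(a,b)=(Q/2)\cdot(3,5)$.

This proves Theorem A in depth two.

## 8. Higher depth

Let $r\ge3$, and assume Theorem A in depth $r-1$. Let $\mathbf s=(a,\mathbf t)$ be zeta-like of depth $r$. By (Q3), $\mathbf t$ is a $p$-power $\varepsilon$ times a listed index.

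**Step 1: an upper bound for $a$.** If $\mathbf t$ is of type (C), then $q\nu(s_r)\le qs_r/(q-1)=w-a$. If it is of type (D), then its weight $w-a$ is a power of $2$ exceeding $s_r$, so Lemma 5.1 gives $2\nu(s_r)\le w-a$. Both contradict (I).

So $\mathbf t$ is of type (A) or (B). Its weight is $W-\varepsilon$, where $W=\varepsilon q^m$ and $m\ge r-1$. Since $s_r<W$, Lemma 5.1 and (I) give
$$w\le W,\qquad\text{that is,}\qquad a\le\varepsilon.\tag{17}$$

**Step 2: a lower bound for $c(a)$.** Now assume that $\mathbf s$ is Eulerian. Put $Q=W/q^r$. This is a power of $p$, possibly with negative exponent, and $\varepsilon\le qQ$.

By Lemma 6.1, raised to the power $\varepsilon$, we have $\operatorname{ord}_dZ_{\mathbf t}=W/q^{d+1}$ for $0\le d\le r-2$. Also $Z_{\mathbf t}$ has no zero in $|u|\le|u_{r-1}|$. By (3),
$$q\operatorname{ord}_{d+1}Z_{\mathbf s}\ge\min(\operatorname{ord}_dZ_{\mathbf s},\ \operatorname{ord}_dZ_{\mathbf t}).$$
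Starting from $\operatorname{ord}_0Z_{\mathbf s}\ge w/q$, and using $W/2<w\le W$, we get
$$\operatorname{ord}_{r-1}Z_{\mathbf s}\ge w/q^r>Q/2.$$
So $Z_{\mathbf s}$ has a dominant monomial at level $r-1$ of some $u$-degree $n>Q/2$. Since $n>0$, the degree $n$ is also dominant for
$$Z_{\mathbf s}-\zeta(\mathbf s)\approx_{r-1}-F_aZ_{\mathbf t}\approx_{r-1}-\zeta(\mathbf t)F_a.$$
Dominant degrees do not decrease when the radius increases, and $r-1>1$. Hence every dominant degree of $F_a$ at level $1$ is at least $n$.

Put $\gamma=c(a)/(q-1)$ and $y=u/u_1$. Remove the constant terms in Lemma 4.3 and use (4). This gives
$$F_a\approx_1C\,(1-R_{c(a)}(y))=C\sum_{\gamma/q\le i\le\gamma}\binom\gamma i\,y^i(1-y)^{\gamma-i}.$$
The lowest degree on the right is the least $i\ge\gamma/q$ with $i\preceq\gamma$. This is at most the largest piece $p^e$ of $\gamma$, because $p^e>\gamma/p$. Thus $p^e\ge n>Q/2$, and so $\gamma\ge p^e\ge Q$. With (17), we obtain
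$$(q-1)Q\le c(a)\le a\le\varepsilon\le qQ.\tag{18}$$

**Step 3: conclusion.** Since $\varepsilon=q^{r-m}Q$, (18) leaves two possibilities.

*Case $m=r-1$.* Then $\varepsilon=qQ$ and $\mathbf t=\varepsilon\mathbf A_{1,r-1}$.

- If $a=qQ$, then $(q-1)\mid a$ forces $q=2$. So $\mathbf s=\varepsilon\cdot(1,1,2,\dots,2^{r-2})$.
- If $a<qQ$, then $Q>1/2$, so $Q$ is an integer. Since $c(a)\ge(q-1)Q\ge qQ/p$, Lemma 5.2 gives $a=qQ-k$ with $k=Q/q^j$. So $\mathbf s=k\,\mathbf A_{j+1,r}$.

*Case $m=r$ and $q=2$.* Then $a=\varepsilon=Q$. Either $\mathbf t=\varepsilon\mathbf A_{2,r-1}$, or $r=3$ and $\mathbf t=\varepsilon\mathbf B_1$. So $\mathbf s$ is $\varepsilon\cdot(1,3,4,\dots,2^{r-1})$ or $\varepsilon\cdot(1,2,5)$.

This completes the proof of Theorem A. ∎

**Proof of Theorem B.** Every tail of a zeta-like index is zeta-like, so it suffices to prove $(q-1)s_1\le s_2$.

For $r=2$, this follows from (I) and $\nu(s_2)\le s_2/(q-1)$. For $r\ge3$, Step 1 shows that $s_1\le\varepsilon$ and that $\mathbf s^-$ is $\varepsilon$ times an index of type (A) or (B). Hence $s_2\ge(q-1)\varepsilon\ge(q-1)s_1$.

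Finally, a zeta-like pair has $(q-1)\mid s_2$ by (Q3). So it equals $(i,j(q-1))$ with $j\ge i$. Its weight is at least $qi$, so weight at most $q^2$ forces $i\le q$. ∎

## References

[AT] G. W. Anderson, D. S. Thakur, *Tensor powers of the Carlitz module and zeta values*, Ann. of Math. 132 (1990).

[Cha] C.-Y. Chang, *Linear independence of monomials of multizeta values in positive characteristic*, Compos. Math. 150 (2014).

[CCM] C.-Y. Chang, Y.-T. Chen, Y. Mishiba, *On Thakur's basis conjecture for multiple zeta values in positive characteristic*, Forum Math. Pi 11 (2023), e26.

[CPY] C.-Y. Chang, M. A. Papanikolas, J. Yu, *An effective criterion for Eulerian multizeta values in positive characteristic*, J. Eur. Math. Soc. 21 (2019); arXiv:1411.0124.

[Che] H.-J. Chen, *Anderson–Thakur polynomials and multizeta values in positive characteristic*, arXiv:1506.06463.

[CNP] K. Chung, T. Ngo Dac, F. Pellarin, *Universal families of Eulerian multiple zeta values in positive characteristic*, arXiv:2111.06973.

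[De] L. Denis, *Indépendance algébrique de logarithmes en caractéristique $p$*, Bull. Austral. Math. Soc. 74 (2006).

[Hu] J. Hu, *Todd's relation conjecture and binary relations for multiple zeta values in positive characteristic*, arXiv:2609.08263.

[IKLNP] B.-H. Im, H. Kim, K. N. Le, T. Ngo Dac, L. H. Pham, *Zagier–Hoffman's conjectures in positive characteristic*, Forum Math. Pi 12 (2024), e18.

[KL] Y.-L. Kuan, Y.-H. Lin, *Criterion for deciding zeta-like multizeta values in positive characteristic*, Exp. Math. 25 (2016), 246–256.

[Lai] L. Lai, *A polynomial basis for the multizeta algebra in positive characteristic*, arXiv:2609.24773.

[LT] J. A. Lara Rodríguez, D. S. Thakur, *Zeta-like multizeta values for $\mathbb F_q[t]$*, Indian J. Pure Appl. Math. 45 (2014); arXiv:1312.4928.

[Th04] D. S. Thakur, *Function Field Arithmetic*, World Scientific, 2004.

[Th09] D. S. Thakur, *Power sums with applications to multizeta and zeta zero distribution for $\mathbb F_q[t]$*, Finite Fields Appl. 15 (2009).

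[Th10] D. S. Thakur, *Shuffle relations for function field multizeta values*, Int. Math. Res. Not. (2010).

[Th17] D. S. Thakur, *Multizeta values for function fields: a survey*, J. Théor. Nombres Bordeaux 29 (2017).

[Ts] H.-C. Tsui, *Multiple zeta values in positive characteristic: a Kaneko–Zagier-type conjecture*, arXiv:2609.37450.
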